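\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{fact}[mydef]{Fact}
\newtheorem{remark}[mydef]{Remark}
\newtheorem{question}[mydef]{Question}
\newtheorem{hypothesis}[mydef]{Hypothesis}

\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\gtp}{\operatorname{gtp}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\nf}{\mathrel{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}}

\title{Amalgamation and forking from categoricity in AECs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abstract elementary classes; categoricity; amalgamation; tameness; forking}

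\begin{document}

\begin{abstract}
We prove in ZFC that an abstract elementary class categorical in all sufficiently large cardinals has, from some cardinal on, amalgamation, tameness, and an independence relation with existence, extension, uniqueness and local character. By the recent proof of Shelah's eventual categoricity conjecture, one high-enough categoricity cardinal suffices. This gives the eventual forms of Grossberg's conjecture that categoricity implies amalgamation, and of the Grossberg--VanDieren conjecture that it implies tameness. It also answers, for large models, a question of Boney, Grossberg, Kolesnikov and Vasey on the existence of forking. We use neither large cardinals nor the weak diamond. Instead, we organize the amalgamation problems of the class into a new categorical AEC, and iterate.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be an abstract elementary class (AEC) that is categorical in every sufficiently large cardinal. We assume nothing else about $K$, and work in ZFC. We prove that for some cardinal $\mu$:

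\begin{enumerate}
\item\label{i-ap} $K_{\ge\mu}$ has amalgamation, and hence a monster model (Theorem \ref{ap}).
\item\label{i-fork} $K_{\ge\mu}$ has an independence relation with existence, extension, uniqueness and local character (Theorem \ref{forking}).
\item\label{i-tame} $K_{\ge\mu}$ is $\mu$-tame (Corollary \ref{tame}).
\item\label{i-dim} The extensions of a model of size greater than $\mu$ are classified, up to isomorphism over it, by a single cardinal (Theorem \ref{dimension}).
\end{enumerate}

A recent preprint of OpenAI \cite{oai} proves Shelah's eventual categoricity conjecture. With that theorem, categoricity in one high-enough cardinal suffices for our results (Corollary \ref{one-cardinal}). Nothing else in this paper depends on it.

We first recall where these problems come from.

Most of the stability theory of AECs is carried out inside a monster model, often assuming tameness as well. Grossberg \cite[Conjecture 2.3]{gro} conjectured that categoricity in a high-enough cardinal implies amalgamation for large models\footnote{This is distinct from the problem of finding a Hanf number for amalgamation, in which no categoricity is assumed.}. Grossberg and VanDieren \cite[Conjecture 1.5]{gv} conjectured that it implies tameness. Boney, Grossberg, Kolesnikov and Vasey \cite{bgkv} showed that a class with a monster model has at most one forking-like relation. They asked whether one exists when the class is also fully tame, fully type short, and categorical in a high-enough cardinal \cite[Question 7.1]{bgkv}. By (\ref{i-fork}) and Corollary \ref{one-cardinal}, it does for large models, and categoricity is the only hypothesis needed.

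Earlier progress has relied on set-theoretic assumptions. Shelah \cite[I.3.8]{shbook} derived amalgamation in $\lambda$ from categoricity in $\lambda$ and $\lambda^+$, provided $2^\lambda<2^{\lambda^+}$. Above a large cardinal, amalgamation, tameness and independence were obtained in \cite{ms,ks,boney,bg,lrv}. Assuming amalgamation and the weak generalized continuum hypothesis, Vasey \cite{vspec} proved the tameness conjecture. Shelah and Vasey \cite{sv} derived excellence from either kind of assumption, and asked whether they are necessary. In ZFC, Vasey \cite{vindep} answered the question of \cite{bgkv} under one more locality hypothesis.

The closest work is \cite{oai}. It constructs amalgamation and a geometry at selected cardinals, and transfers categoricity by lifting isomorphisms between finite systems of models. Amalgamation, tameness and forking on a tail are not among the results it announces. Esp\'indola \cite{esp} has announced topos-theoretic proofs of eventual categoricity and of Grossberg's conjecture. We do not use that work, and the conjecture is still quoted as open in \cite{hmp}.

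Our main idea is the following. We show that large models of $K$ have bases, and that at many cardinals of cofinality $\omega$ an extension is determined by its basis. We then consider the \emph{spans} $N_1\succ M\prec N_2$, with their bases named and put in bijection. The spans form an AEC, which is again categorical in many cardinals. So what we proved about $K$ applies to the spans, then to the spans of spans, and so on. A short induction shows that all these classes are categorical on a tail. Categoricity of the class of spans implies amalgamation.

Section \ref{prelim} fixes notation. Section \ref{types} develops a notion of type for any AEC categorical in unboundedly many cardinals, and Section \ref{geometry} builds prime models and bases. The tools of these two sections go back to \cite{bl,ms,sh394} and \cite[Chapter IV]{shbook}, and most have counterparts in \cite{oai}. In particular, Lemma \ref{reversal} and the plan of its proof are from \cite{oai}. We prove the versions we need. Section \ref{spans} contains the new argument, and Section \ref{applications} deduces (\ref{i-ap})--(\ref{i-dim}). A reader who wants to see the idea first can begin with Section \ref{spans}.

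\section{Notation and prerequisites}\label{prelim}

For background on AECs, see \cite{baldwin}. We write $\prec$ for the strong substructure relation, and ``submodel'', ``extension'' and ``embedding'' refer to it. Categoricity in $\lambda$ includes the existence of a model of size $\lambda$. A \emph{$\kappa$-tuple} is a sequence of length less than $\kappa^+$. We often identify a set with an enumeration of it. A statement holds for \emph{almost all $\theta$} if it holds for all cardinals of cofinality $\omega$ in some closed unbounded class.

\subsection{Ehrenfeucht--Mostowski models}

\begin{fact}[{\cite[Chapter 8]{baldwin}}]
If $K$ has arbitrarily large models, there is a functor $E$ from nonempty linear orders to $K$ such that:
\begin{enumerate}
\item $I\subseteq I'$ implies $E(I)\prec E(I')$, and $|I|\le\|E(I)\|\le|I|+\LS(K)$.
\item Every element of $E(I)$ is the value of one of $\LS(K)$-many terms at a finite increasing tuple from $I$. Order embeddings act by substitution.
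\end{enumerate}
\end{fact}

A \emph{support} of a tuple $\bar a\in E(I)$ is a suborder $s$ with $\bar a\in E(s)$. We always take supports of $\kappa$-tuples to have size at most $\kappa$. The pair $(s,\bar a)$, up to order isomorphism, is a \emph{shape} of $\bar a$. For each $\kappa$ there is only a set of shapes.

A \emph{cut} of an order is a partition into an initial and a final segment, possibly empty. An order is \emph{$\kappa^+$-saturated} if there is a point strictly between any two subsets $X<Y$ of size at most $\kappa$. Each of its open intervals then contains a copy of every order of size at most $\kappa$. Fix such an order $B_\kappa$ of size $2^\kappa$. Products are ordered lexicographically.

\begin{remark}
If $S$ is a set of ordinals with a largest element, then $S\times B_\kappa$ is $\kappa^+$-saturated. Indeed, given $X<Y$, there is a point between them in the first copy of $B_\kappa$ that meets $Y$, or in the last copy if $Y=\emptyset$.
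\end{remark}

\subsection{Independence relations}

Suppose for a moment that $K$ has amalgamation, joint embedding and no maximal models, and work in its monster model. Following \cite{bgkv}, an \emph{independence relation} is an automorphism-invariant relation $A\nf_M N$, for $A$ a set and $M\prec N$ models, which is preserved by shrinking $A$ or $N$ (monotonicity) and by enlarging $M$ inside $N$ (base monotonicity). The properties that concern us are:

\begin{itemize}
\item $(E)$ Existence and extension: $A\nf_M M$. If $A\nf_M N$ and $N\prec N'$, then $A'\nf_M N'$ for some $A'$ with $\gtp(A'/N)=\gtp(A/N)$.
\item $(U)$ Uniqueness: if $A\nf_M N$, $A'\nf_M N$ and $\gtp(A/M)=\gtp(A'/M)$, then $\gtp(A/N)=\gtp(A'/N)$.
\item $(L)$ Local character: if $\delta$ is regular and large enough in terms of $|A|$, and $(M_i)_{i\le\delta}$ is increasing continuous, then $A\nf_{M_i}M_\delta$ for some $i<\delta$.
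\end{itemize}

\begin{fact}[{\cite[Corollaries 5.18 and 5.19]{bgkv}}]\label{canon}
At most one independence relation has $(E)$, $(U)$ and $(L)$. Such a relation is symmetric and right transitive.
\end{fact}

\section{Types without a monster model}\label{types}

In this section, we show that short tuples in large models behave as they would in a monster model, and that isolated types are dense. It is essential for Section \ref{spans} that we use only the following assumption.

\begin{hypothesis}
$K$ is an AEC categorical in unboundedly many cardinals. The letter $\kappa$ denotes a cardinal at least $\LS(K)$.
\end{hypothesis}

\subsection{Reversing embeddings}

When $\lambda^\kappa=\lambda$, results like the next one go back to \cite{kueker} and \cite[Chapter IV]{shbook}. The removal of cardinal arithmetic is due to \cite{oai}.

\begin{lem}[Reversal]\label{reversal}
For every $\kappa$, the following holds in every large-enough categoricity cardinal $\lambda$: if $M\prec N$ are in $K_\lambda$ and $\bar a\in M$ is a $\kappa$-tuple, then some embedding $N\to M$ fixes $\bar a$.
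\end{lem}
\begin{proof}
Let $S,S'$ denote infinite sets of ordinals with a largest element. Let $I(S)$ be the set of finite sequences from $S\times B_\kappa$, ordered lexicographically, with a sequence below its proper extensions. A \emph{cone} is the set of all extensions of one sequence. It is isomorphic to $I(S)$. We need two observations.

(a) \emph{Let $S\subseteq S'$ and $s\subseteq I(S)$ with $|s|\le\kappa$. A cut of $s$ realized by some $x\in I(S')\setminus s$ contains a cone of $I(S)$.}

Let $T$ be the tree of initial segments of members of $s$. If $x\in T$, take the cone of an immediate successor of $x$ lying below those in $T$. If not, let $\eta$ be the longest initial segment of $x$ in $T$. Take the cone of an immediate successor of $\eta$ placed like $x$ among those in $T$. Both exist by saturation of $S\times B_\kappa$.

(b) \emph{If $|S|=|S'|=\lambda$, then $I(S)$ embeds into $I(S')$.}

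Every ordinal in $(1,\lambda^+)$ is a sum of at most $\lambda$ smaller ones. By induction, every ordinal below $\lambda^+$ is the order type of an antichain in the tree ${}^{<\omega}\lambda$. Hence $S\times B_\kappa$ embeds onto an antichain of $I(S')$. Extend this map by concatenation.

A \emph{label} of a $\kappa$-tuple $\bar a\in E(I(S))$ is a shape $(s,\bar a)$ together with the set of cuts of $s$ realized in $I(S)$. By (a), labels do not change when $S$ grows. By (a) and (b), if $|S|=|S'|$ and $\bar a\in E(I(S))$, $\bar b\in E(I(S'))$ have a common label, then an embedding $E(I(S))\to E(I(S'))$ sends $\bar a$ to $\bar b$.

Let $\nu\ge2^\kappa$ bound the number of labels, and let $\lambda>\nu$ be a categoricity cardinal. The pairs $(M,\bar a)$ with $M\in K_\lambda$ fall into at most $\nu$ classes under mutual embeddability. Call $\bar a$ \emph{maximal in $M$} if every extension of $M$ in $K_\lambda$ embeds into $M$ over $\bar a$. Embeddings in $K_\lambda$ preserve maximality, so it is determined by a label. Every tuple is maximal in some extension, since otherwise a chain of length $\nu^+$ would pass through $\nu^+$ classes.

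Let $\Lambda(\lambda)$ be the set of labels of maximal tuples. It has only a set of possible values. So if $\lambda$ is large enough, there is a categoricity cardinal $\lambda'>\lambda^\kappa$ with $\Lambda(\lambda')=\Lambda(\lambda)$.

Let $M\in K_\lambda$. Since $M\cong E(\lambda)$, it has an extension of size $\lambda'$. A chain of length $\lambda^\kappa$ then gives $N'\in K_{\lambda'}$ in which every $\kappa$-tuple from $M$ is maximal. Write $N'=E(I(\lambda'+1))$, and choose $S\subseteq\lambda'+1$ of size $\lambda$ with $M\prec E(I(S))$. Every $\kappa$-tuple from $M$ has a label in $\Lambda(\lambda')=\Lambda(\lambda)$, so is maximal in $E(I(S))$.

Repeating this step $\kappa^+$ times gives a member of $K_\lambda$ in which every $\kappa$-tuple is maximal. By categoricity, all members of $K_\lambda$ have this property.
\end{proof}

\subsection{Types and levels}

Fix $\kappa$ and let $\lambda$ be as in Lemma \ref{reversal}. For $\kappa$-tuples $\bar a\in M$ and $\bar b\in N$, where $M,N\in K_{\ge\lambda}$, write $\bar a\sim_\lambda\bar b$ if an embedding between some $M_0\prec M$ and $N_0\prec N$ of size $\lambda$ sends $\bar a$ to $\bar b$. By the lemma, any $M_0,N_0$ of size $\lambda$ containing the tuples will then do, and $\sim_\lambda$ is an equivalence relation.

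Tuples with a common shape are equivalent, since linear orders amalgamate. By categoricity, every class contains a tuple in $E(\lambda)$. The relation $\sim_\lambda$ gets finer as $\lambda$ grows, so the relation it induces on shapes is eventually constant. Thus there is a categoricity cardinal $\lambda_\kappa>\kappa$ such that, for all categoricity cardinals $\lambda\ge\lambda_\kappa$, the relations $\sim_\lambda$ and $\sim_{\lambda_\kappa}$ agree on $K_{\ge\lambda}$. We take $\lambda_\kappa$ increasing in $\kappa$.

\begin{mydef}[Types]\label{type-def}
For $\kappa$-tuples in models of size at least $\lambda_\kappa$, we write $\bar a\equiv\bar b$, and say that they have the same \emph{type}, if $\bar a\sim_{\lambda_\kappa}\bar b$. We write $\bar a\equiv_A\bar b$ for $\bar aA\equiv\bar bA$. Types in $E(I)$ are computed in $E(I')$, for any large-enough $I'\supseteq I$.
\end{mydef}

\begin{prop}\label{basic}
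For $\kappa$-tuples in models of size at least $\lambda_\kappa$:
\begin{enumerate}
\item Embeddings preserve types, and a shape determines a type.
\item\label{forth} If $\bar a\bar c\in M$, $\bar b\in N$ and $\bar a\equiv\bar b$, then $\bar a\bar c\equiv\bar b\bar d$ for some $\bar d\in N$.
\item\label{emb} A map $\bar a\mapsto\bar b$, where $\bar a\equiv\bar b$ and $\bar a$ enumerates a submodel, is an embedding.
\item\label{count} Let $\nu\ge\kappa$. Over a set of size $\nu$ in a model of size at least $\lambda_\nu$, there are at most $\nu^\kappa$ types of $\kappa$-tuples.
\end{enumerate}
\end{prop}
\begin{proof}
The first three are immediate. For (\ref{count}), by (\ref{forth}) we may work in $E(\lambda_\nu)$. There are at most $\nu^\kappa$ choices of terms, and at most $\nu^\kappa$ order types of $\kappa$-tuples over a set of $\nu$ ordinals.
\end{proof}

The next lemma is a form of Shelah's weak tameness \cite{sh394}.

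\begin{lem}\label{hanf}
For every $\kappa$ there is $\chi_\kappa\ge2^\kappa$ with the following property. Let $I\subseteq I'$, with $I$ $\chi_\kappa^+$-saturated. If two $\kappa$-tuples $\bar c,\bar c'\in E(I')$ have the same type over every subset of $E(I)$ of size at most $\chi_\kappa$, then $\bar c\equiv_{E(I)}\bar c'$.
\end{lem}
\begin{proof}
A \emph{configuration} consists of an order $s$ of size at most $2^\kappa$, $\kappa$-tuples $\bar c,\bar c'\in E(s)$, a nonempty $r\subseteq s$, and a set $\Gamma$ of cuts of $s$. An order $u\supseteq s$ \emph{separates} it if all points of $u\setminus s$ realize cuts in $\Gamma$, and $\bar c,\bar c'$ have different types over $E(r\cup(u\setminus s))$. There is only a set of configurations. Choose $\chi_\kappa$ so that each one that can be separated is separated by an order of size at most $\chi_\kappa$.

Given $I,\bar c,\bar c'$, let $s$ be a support of $\bar c\bar c'$ meeting $I$. The points of $I$ in a cut of $s$ form a convex subset of $I$. After adding to $s$ those which are singletons, each of these subsets is empty or contains an open interval of $I$. Let $r=s\cap I$, and let $\Gamma$ be the set of cuts realized in $I$.

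If $\bar c\not\equiv_{E(I)}\bar c'$, then $s\cup I$ separates this configuration. So does some $u$ of size at most $\chi_\kappa$. By saturation, $u$ embeds into $s\cup I$ over $s$, contradicting the hypothesis.
\end{proof}

\begin{mydef}[Levels]
Fix a closed unbounded class of cardinals $\theta>\LS(K)$ such that $\kappa<\theta$ implies $\lambda_\kappa,\chi_\kappa<\theta$. Its members of cofinality $\omega$ are the \emph{levels}. A \emph{limit level} is a level which is a limit of levels.

When a level $\theta$ is fixed, \emph{small} means of size less than $\theta$. We write $\bar c\equiv^\theta_M\bar c'$ if $\bar c\equiv_D\bar c'$ for every small $D\subseteq M$. The two tuples may lie in different extensions of $M$.
\end{mydef}

Levels are strong limit cardinals, and almost all $\theta$ are limit levels. Our arguments work for any choice of the class, so we may shrink it later.

\begin{lem}\label{level}
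Let $\theta$ be a level and $\kappa<\theta$.
\begin{enumerate}
\item\label{homog} If $M,N\in K_\theta$ and $\bar a\in M$, $\bar b\in N$ are small with $\bar a\equiv\bar b$, then an isomorphism $M\cong N$ sends $\bar a$ to $\bar b$. In particular, $K$ is categorical in $\theta$.
\item\label{nop} Among any $(2^{2^\kappa})^+$ $\kappa$-tuples $\bar e_i$ of the same length in a model of size $\theta$, there are $i<j$ with $\bar e_i\bar e_j\equiv\bar e_j\bar e_i$.
\item\label{weak-tame} Let $M\in K_\theta$. If $\kappa$-tuples $\bar c,\bar c'$ have the same type over every subset of $M$ of size at most $\chi_\kappa$, then $\bar c\equiv^\theta_M\bar c'$.
\end{enumerate}
\end{lem}
\begin{proof} \
\begin{enumerate}
\item Go back and forth in $\omega$ steps, using Proposition \ref{basic}(\ref{forth}).
\item Work in $E(\theta)$. By the Erd\H{o}s--Rado theorem, infinitely many $\bar e_i$ are given by the same terms, on supports $s_i$ such that the order type of $s_is_j$ is constant for $i<j$. By compactness for linear orders, for any order $Q$ there are tuples $(\bar e'_q)_{q\in Q}$ in some $E(I)$ whose increasing pairs have this same shape. Take $Q$ of size greater than $2^\kappa$, with a dense subset $Q_0$ of size $2^\kappa$. If the conclusion fails, the $\bar e'_q$ have distinct types over $\{\bar e'_p:p\in Q_0\}$. This contradicts Proposition \ref{basic}(\ref{count}).
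\item Write $M=E((\theta+1)\times B_{\chi_\kappa})$. A small subset of $M$ lies in $E(I)$ for some $I=S\times B_{\chi_\kappa}$, where $S$ is small and contains $\theta$. Realize the types of $\bar c$ and $\bar c'$ over $E(I)$ inside $M$, and apply Lemma \ref{hanf}. \qedhere
\end{enumerate}
\end{proof}

\subsection{Universal extensions}

\begin{lem}\label{universal}
Let $\theta$ be a level and let $M\prec N$ be in $K_\theta$. If $M\prec N^*$ and $\|N^*\|\ge\lambda_\theta$, then $N$ embeds into $N^*$ over $M$.
\end{lem}
\begin{proof}
We may assume $N^*=E(\lambda)$, with $\lambda=\lambda_\theta$. Suppose that $\bar a\in N$ and $\bar b\in N^*$ are small, with $\bar a\equiv^\theta_M\bar b$. Given a small $\bar c\in N$, we find $\bar d\in N^*$ with $\bar a\bar c\equiv^\theta_M\bar b\bar d$. This suffices, by Proposition \ref{basic}(\ref{emb}), since $N$ is the union of an $\omega$-chain of small submodels.

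Say $\bar a\bar c$ is a $\kappa$-tuple, $\kappa<\theta$, and fix a small $\nu\ge\chi_\kappa$. Let $I=(\lambda+1)\times(\theta+1)$, and identify $x<\lambda$ with $(x,\theta)$. For a large regular $\Theta$, take an elementary submodel $Z$ of $H(\Theta)$ of size $2^\nu$, closed under $\nu$-sequences. Let it contain the objects above, $E(I)$ with its terms, and the relation $\equiv$ between $\nu$-tuples of $N$ and of $E(I)$.

Since $M\cap Z$ is small, there is $\bar d^*\in N^*$ with $\bar a\bar c\equiv_{M\cap Z}\bar b\bar d^*$. Let $s\subseteq\lambda$ be a support of $\bar d^*$. Replace each $x\in s\setminus Z$ by the point
\[
\bigl(\min(Z\cap[x,\lambda]),\ \operatorname{otp}(s\cap x)\bigr)\in I\cap Z.
\]
This preserves the order type of $s$ over $\lambda\cap Z$. The resulting tuple $\bar d'\in E(I)$ belongs to $Z$. The elements of $\bar b$ and of $M\cap Z$ have supports inside $Z$, so $\bar a\bar c\equiv_{M\cap Z}\bar b\bar d'$.

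By elementarity, $\bar a\bar c\equiv_D\bar b\bar d'$ for \emph{every} $D\subseteq M$ of size at most $\nu$. Since $\|N^*\|=\lambda_\theta$, some $\bar d_\nu\in N^*$ has the same type as $\bar d'$ over $M\bar b$.

By Lemma \ref{level}(\ref{weak-tame}), $\bar b\bar d_\nu\equiv^\theta_M\bar b\bar d_{\nu'}$ for all small $\nu,\nu'\ge\chi_\kappa$. So any one $\bar d_\nu$ is as desired.
\end{proof}

\begin{cor}\label{omit}
Let $\theta$ be a level, let $M\prec N$ be in $K_\theta$, and let $a\in N\setminus M$. For every $\lambda\ge\lambda_\theta$ there are $M^+\prec N^+$ in $K_\lambda$ with $M\prec M^+$, $N\prec N^+$ and $a\notin M^+$.
\end{cor}
\begin{proof}
Let $I_1,I_2$ be orders of size $\lambda$. By Lemma \ref{universal}, we may assume $M=E(\theta)$ and $N\prec E(\theta+I_1)$. Let $N^+=E(\theta+I_1+I_2)$ and $M^+=E(\theta+I_2)$.

Suppose $a$ has finite supports $s\subseteq\theta+I_1$ and $u\subseteq\theta+I_2$. Some order embedding of $s\cup u$ fixes $u$ and sends $s$ into $\theta$. The induced map fixes $a$ and sends it into $M$, a contradiction.
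\end{proof}

The following is our substitute for superstability.

\begin{lem}\label{chain}
Let $\theta$ be a level, and let $M$ be the union of an increasing chain $(M_i)_{i<\delta}$ of models of size at least $\lambda_\theta$. Let $\bar a$ be a finite tuple in an extension of $M$. For every small $D\subseteq M$ there are $i<\delta$ and $D'\subseteq M_i$ with $\bar aD\equiv\bar aD'$.
\end{lem}
\begin{proof}
We may assume that $\delta$ is regular and $\delta\le|D|$. Build increasing continuous sequences of ordinals $\alpha_i\in[\theta,\theta^+)$ and embeddings $g_i:E(\alpha_i)\to M_i$, such that $\alpha_{i+1}\ge\alpha_i+\theta$ and the range of $g_{i+1}$ contains $D\cap M_i$.

\emph{This is possible.} Given $g_i$, take $M'\prec M_{i+1}$ of size $\theta$ containing its range and $D\cap M_i$. By Lemma \ref{universal}, $g_i^{-1}$ extends to $h:M'\to E(\alpha_i+\lambda_\theta)$. Collapsing a support, we may assume that $h$ maps into $E(\alpha_{i+1})$ for a suitable $\alpha_{i+1}$. By Lemma \ref{universal} again, $h^{-1}$ extends to $g_{i+1}$.

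\emph{This is enough.} Let $\alpha=\sup_i\alpha_i$, and identify $E(\alpha)$ with its image, which contains $D$. By Lemma \ref{universal}, we may assume $\bar a\in E(\alpha+\lambda_\theta)$. A finite support of $\bar a$ meets $\alpha$ inside some $\alpha_i$. Move the part of a support of $D$ that lies in $[\alpha_i,\alpha)$ into $[\alpha_i,\alpha_{i+1})$. This gives $D'$.
\end{proof}

\subsection{Isolation}

\begin{mydef}
A set $C$ \emph{isolates} a tuple $\bar c$ if the following holds at every level $\theta>|\bar cC|$. Let $C'\subseteq M\in K_\theta$, and let $\bar c',\bar c''$ be tuples in extensions of $M$ whose first entries are not in $M$. If $\bar c'C'\equiv\bar cC\equiv\bar c''C'$, then $\bar c'\equiv^\theta_M\bar c''$.
\end{mydef}

This depends only on the type of $\bar cC$.

\begin{lem}[Density of isolated types]\label{density}
Let $\theta$ be a limit level and let $M\prec N$ be in $K_\theta$. Let $C_0\subseteq M$ and $\bar c\in N$ be small, with the first entry $a$ of $\bar c$ outside $M$. Then there are a small $C$ with $C_0\subseteq C\subseteq M$, and $\bar c'$ in an extension of $M$, such that $\bar c'\equiv_{C_0}\bar c$, the first entry of $\bar c'$ is outside $M$, and $C$ isolates $\bar c'$.
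\end{lem}
\begin{proof}
Let $\kappa=|\bar cC_0|+\LS(K)$ and $\chi=\chi_\kappa$. Fix a level $\theta_1$ with $\kappa<\theta_1<\theta$. A \emph{pair} consists of $M'\prec N'$ in $K_{\theta_1}$ with $C_0\subseteq M'$, $\bar c\in N'$ and $a\notin M'$. Pairs are ordered by $\prec$ in each coordinate. Start with a pair inside $(M,N)$.

We claim that it has an extension $(M^*,N^*)$, with a set $D\subseteq M^*$ of size less than $\theta_1$, such that:
\begin{quote}
$(\ast)$ If $(M',N')$ extends $(M^*,N^*)$ and $\bar d\equiv_D\bar d'$ are $\chi$-tuples from $M'$, then $\bar c\bar d\equiv\bar c\bar d'$.
\end{quote}
If not, build a continuous chain of pairs $(M_i,N_i)$, for $i<(2^{2^\chi})^+$, with tuples $\bar e_i=\bar c_i\bar d_i\bar d'_i$ in $M_{i+1}$. Choose $\bar d_i,\bar d'_i$ of length $\chi$, with the same type over all earlier $\bar e_j$, but with $\bar c\bar d_i\not\equiv\bar c\bar d'_i$. Let $\bar c_i$ realize the type of $\bar c$ over $\{\bar d_j\bar d'_j:j\le i\}$. For $i<j$ we have $\bar c_i\bar d_j\equiv\bar c_i\bar d'_j$ and $\bar c_j\bar d_i\not\equiv\bar c_j\bar d'_i$. This contradicts Lemma \ref{level}(\ref{nop}).

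By Corollary \ref{omit}, extend $(M^*,N^*)$ to $M^+\prec N^+$ in $K_\theta$ with $a\notin M^+$. We show that, in $N^+$, $M^*$ isolates $\bar c$.

Suppose $M^*$ is a submodel of some $M_1$ whose size is a level above $\theta_1$. Let $\bar c',\bar c''$ have first entries outside $M_1$, and let $\bar c'M^*$ and $\bar c''M^*$ both have the type of $\bar cM^*$. Given a $\chi$-tuple $\bar d\in M_1$, choose $\bar d'\in M^*$ with $\bar d'\equiv_D\bar d$. By Proposition \ref{basic}, $N^*$ embeds over $M^*$ into the extension of $M_1$ containing $\bar c'$, with $\bar c\mapsto\bar c'$. So $(\ast)$ applies to $\bar c'$, and likewise to $\bar c''$. Hence
\[
\bar c'\bar d\equiv\bar c'\bar d'\equiv\bar c''\bar d'\equiv\bar c''\bar d .
\]
Isolation follows from Lemma \ref{level}(\ref{weak-tame}).

Finally, $M^+\cong M$ over $C_0$ by Lemma \ref{level}(\ref{homog}). Transport $M^*$ and $\bar c$ along this isomorphism.
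\end{proof}

\section{Prime models and bases}\label{geometry}

We now carry out a Baldwin--Lachlan analysis at the limit levels.

\begin{mydef}
Let $K$ be an AEC categorical in unboundedly many cardinals, with a unary predicate $P$. The elements of $P$ are called \emph{points}. We say $K$ is \emph{geometric} if:
\begin{itemize}
\item $(G_1)$ Every proper extension of a model contains a new point.
\item $(G_2)$ For almost all $\theta$: if $M\in K_\theta$, and $a,a'\notin M$ are points in extensions of $M$, then $a\equiv^\theta_M a'$.
\end{itemize}
\end{mydef}

\begin{hypothesis}
In this section, $K$ is geometric, and the levels are chosen so that $(G_2)$ holds at each. Let $\chi=\chi_{\LS(K)}$, let $\theta_0$ be the least level, and let $\theta_*$ be the least limit level.
\end{hypothesis}

\subsection{Prime models}

\begin{lem}\label{prime}
Let $\theta$ be a limit level, let $M\prec N$ be in $K_\theta$, and let $a\in N\setminus M$ be a point. There is $M(a)\prec N$, containing $M$ and $a$, such that:
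\begin{enumerate}
\item $M(a)$ is the union of a chain $(A_j)_{0<j<\omega}$ of small submodels of size at least $\lambda_{\theta_0}$. Each $A_j$, listed with $a$ first, is isolated by a small $C_j\subseteq M$.
\item If $M\prec N'$ and $b\in N'\setminus M$ is a point, then $M(a)$ embeds into $N'$ over $M$, with $a\mapsto b$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $M=\bigcup_{j<\omega}X_j$, with $\lambda_{\theta_0}\le|X_j|<\theta$. By $(G_2)$, $C_0=\emptyset$ isolates $A_0=\{a\}$.

Given $A_j$ and $C_j$, take a small $A\prec N$ containing $A_j\cup X_j$. By Lemma \ref{density}, there are $A'\equiv_{C_jX_j}A$, with first entry outside $M$, and a small $C_{j+1}\subseteq M$ which contains $C_j\cup X_j$ and isolates $A'$. Since $C_j$ isolates $A_j$, the copy of $A_j$ in $A'$ has the same type as $A_j$ over $C_{j+1}$. So $A_j$ extends to $A_{j+1}\subseteq N$ with $A_{j+1}\equiv_{C_{j+1}}A'$. This is a submodel of $N$ containing $X_j$. Let $M(a)=\bigcup_jA_j$.

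For (2), let $f_0(a)=b$. Given $f_j$ with $f_j(A_j)\equiv^\theta_MA_j$, extend it to $f_{j+1}:A_{j+1}\to N'$ preserving the type over $C_{j+1}$. By isolation, $f_{j+1}(A_{j+1})\equiv^\theta_MA_{j+1}$. The union of the $f_j$ is as desired.
\end{proof}

\subsection{The pregeometry}

\begin{mydef}
Let $\theta$ be a level, $N\in K_\theta$, and $D\subseteq N$ small. A point $a\in N$ is \emph{free over $D$} if some $M\prec N$ of size $\theta$ contains $D$ and omits $a$. A finite tuple of points is \emph{generic over $D$} if each entry is free over $D$ and the earlier entries.
\end{mydef}

\begin{lem}\label{generic}
The generic $n$-tuples over $D$ are the realizations of a single type over $D$, which does not depend on $\theta$. A permutation of a generic tuple is generic.
\end{lem}
\begin{proof}
By Lemma \ref{level}(\ref{homog}), freeness depends only on the type of $aD$. The same lemma gives existence of a free type from $(G_1)$, and its uniqueness from $(G_2)$. A witness to freeness at one level can be cut down to any lower level above $|D|$, so the free type is the same at both. The first claim follows by induction on $n$.

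For the second, it is enough to treat pairs. Choose a long sequence of points $a_i$, each free over $D$ and the earlier ones. By Lemma \ref{level}(\ref{nop}), $a_ia_j\equiv_Da_ja_i$ for some $i<j$.
\end{proof}

Thus both notions make sense in any model of size at least $\theta$, and do not depend on that model.

\begin{mydef}
Let $M\prec N$ be in $K_{\ge\theta_*}$. For $A\subseteq P(N)$, let $\cl_M(A)$ be the set of points that are not free over $D\cup A_0$, for some $D\subseteq M$ of size at most $\chi$ and some finite $A_0\subseteq A$.
\end{mydef}

This is a pregeometry. Transitivity holds because a point which is not free over a set lies in every large submodel containing that set. Exchange is the symmetry in Lemma \ref{generic}. If $M\prec M'\prec N$, then $P(M')$ is closed.

We call a set \emph{independent over $M$} if it is $\cl_M$-independent. A \emph{basis of $N$ over $M$} is a $\cl_M$-basis of $P(N)$. A finite tuple is independent over $M$ exactly when it is generic over every subset of $M$ of size at most $\chi$. If $\|M\|$ is a level, the tuple is then generic over every small subset of $M$. To see this, use Lemma \ref{level}(\ref{weak-tame}) to compare it with a tuple of new points taken from successive extensions of $M$.

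\begin{lem}[Domination]\label{domination}
Let $M(a)$ be as in Lemma \ref{prime}, and let $\bar b$ be a finite tuple in an extension of it. If $a\bar b$ is independent over $M$, then $\bar b$ is independent over $M(a)$. In particular, $\{a\}$ is a basis of $M(a)$ over $M$.
\end{lem}
\begin{proof}
Work in a model of size $\theta$. Fix $j$, and let $\bar b^*$ be generic over $A_jC_j$. Both $a\bar b$ and $a\bar b^*$ are generic over $C_j$. So there is $A^*$, with first entry $a$, such that $A^*\bar b\equiv_{C_j}A_j\bar b^*$.

By symmetry, $a$ is free over $C_j\bar b$. Hence some submodel of size $\theta$ contains $C_j\bar b$ and omits $a$. Isolation gives $A^*\bar b\equiv A_j\bar b$, so $\bar b$ is generic over $A_j$. Now apply Lemma \ref{chain}, at the level $\theta_0$, to the chain $(A_j)_{0<j<\omega}$.
\end{proof}

\begin{lem}\label{localize}
Let $M_0\prec M\prec N$ be in $K_{\ge\theta_*}$. Then $\cl_M(A)=\cl_{M_0}(P(M)\cup A)$ for all $A\subseteq P(N)$.
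\end{lem}
\begin{proof}
We may assume $\|M_0\|=\theta_*$, since the general case follows by applying this case to both $M_0$ and $M$. A tuple independent over $M$ is clearly $\cl_{M_0}$-independent over $P(M)$. For the converse, we may also assume $\|M\|=\theta_*$, because independence is tested on subsets of size $\chi$.

By $(G_1)$ and Lemma \ref{prime}, $M$ is the last term of a continuous chain $(M_\alpha)$ starting at $M_0$, with $M_{\alpha+1}=M_\alpha(a_\alpha)$. We show by induction on $\alpha$ that every finite $\bar b$ which is $\cl_{M_0}$-independent over $\{a_\beta:\beta<\alpha\}$ is independent over $M_\alpha$.

At limits, use Lemma \ref{chain}. At $\alpha+1$, the tuple $a_\alpha\bar b$ is $\cl_{M_0}$-independent over $\{a_\beta:\beta<\alpha\}$, since $P(M_\alpha)$ is closed. So it is independent over $M_\alpha$, and Lemma \ref{domination} applies.
\end{proof}

In particular, a basis of $M$ over $M_0$ and a basis of $N$ over $M$ together form a basis of $N$ over $M_0$. We use this without comment.

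\begin{remark}\label{trace}
Let $S$ be a basis of $N$ over $M$, let $\theta_*\le\nu\le\|M\|$, and let $X\subseteq N$ have size at most $\nu$. There are $M_1\prec M$ and $N_1\prec N$ of size $\nu$ such that $X\subseteq N_1$, $X\cap M\subseteq M_1\prec N_1$, and $S\cap N_1$ is a basis of $N_1$ over $M_1$.

Indeed, fix $M_0\prec M$ of size $\theta_*$. Each point of $N$ is in the $\cl_{M_0}$-closure of a finite subset of $P(M)\cup S$, so we can close off in $\omega$ steps. The condition on $S\cap N_1$ is preserved by unions of chains.
\end{remark}

\subsection{Extending bijections between bases}

\begin{thm}\label{relative}
Let $\theta$ be a limit level. Let $M\prec N$ and $M'\prec N'$ be in $K_\theta$, with bases $S$ of $N$ over $M$ and $S'$ of $N'$ over $M'$. For any $f:M\cong M'$ and any bijection $g:S\to S'$, the map $f\cup g$ extends to an isomorphism $N\cong N'$.
\end{thm}
\begin{proof}
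List $S$ as $(a_\alpha)_{\alpha<|S|}$. Build continuous chains of models $M_\alpha\prec N$ and embeddings $f_\alpha:M_\alpha\to N'$, starting from $M$ and $f$. We require that $\{a_\beta:\beta<\alpha\}$ is a basis of $M_\alpha$ over $M$, on which $f_\alpha$ agrees with $g$.

By independence, $a_\alpha\notin M_\alpha$ and $g(a_\alpha)\notin f_\alpha[M_\alpha]$. So Lemmas \ref{prime} and \ref{domination} let us take $M_{\alpha+1}=M_\alpha(a_\alpha)$. The last model contains $S$, hence all points of $N$. By $(G_1)$ it is $N$. For the same reason, its image is $N'$.
\end{proof}

We also need a version in which the base is small. Let $M_*=E((\theta_*+1)\times B_\chi)$.

\begin{thm}\label{absolute}
Let $\theta>\theta_*$ be a limit level, and let $N,N'\in K_\theta$. Let $M_0\prec N$ and $M'_0\prec N'$ realize the type of $M_*$, and let $J,J'$ be bases of $N,N'$ over them. Every bijection $\pi:J\to J'$ extends to an isomorphism $N\cong N'$ sending the tuple $M_0$ to $M'_0$.
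\end{thm}
\begin{proof}
Call a small $A$ with $M_0\prec A\prec N$ \emph{suitable} if $J\cap A$ is a basis of $A$ over $M_0$, and $A$ has the type of $E(I_A)$ for some $\chi^+$-saturated order $I_A$. Use the same term in $N'$. The model $M_0$ is suitable. By Lemma \ref{level}(\ref{homog}), we can write $N=E((\theta+1)\times B_\chi)$ with $M_0=M_*$. Closing off in $\omega$ steps shows that every small set lies in a suitable model of the form $E(X\times B_\chi)$, with $\theta\in X$.

\emph{Claim.} If $A$ is suitable, then in some extension of $N$ there is $M\succ A$ of size $\theta$ over which $J\setminus A$ is independent.

Write $N=E(I)$ with $A=E(I_A)$, and let $M=E(I_A+\theta)\prec E(I+\theta)$. Let $T$ be a basis of $M$ over $A$, and let $\bar t$ be a finite tuple of distinct members of $T$. By saturation of $I_A$, any $D\subseteq N$ of size at most $\chi$ can be moved into $A$ without changing the type of $\bar tD$. So $T$ is independent over $N$. Hence $T$ and $J\setminus A$ together are independent over $A$, and the claim follows from Lemma \ref{localize}.

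Now consider the type-preserving bijections $h:A\to A'$ between suitable models that send $M_0$ to $M'_0$ and agree with $\pi$ on $J\cap A$. Then $\pi[J\cap A]$ is a basis of $A'$ over $M'_0$, so it equals $J'\cap A'$. It is enough to extend such an $h$ to a given suitable $A^+\supseteq A$, since we can then go back and forth in $\omega$ steps.

Let $S=(J\cap A^+)\setminus A$. Take $M\succ A$ and $M'\succ A'$ as in the claim, and extend $h$ to $M\cong M'$ by Lemma \ref{level}(\ref{homog}). After enlarging the ambient models, $S$ and $\pi[S]$ can each be completed to a basis over $M$, respectively $M'$, by adding $\theta$ points. By Theorem \ref{relative}, $AS\equiv A'\pi[S]$. So $h\cup(\pi\restriction S)$ extends to a type-preserving map $A^+\to N'$. Its image has the basis $\pi[J\cap A^+]$, and so is suitable.
\end{proof}

\section{The class of spans}\label{spans}

So far, all our isomorphisms live at cardinals of cofinality $\omega$. In this section, we obtain them at every large cardinal.

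\subsection{Based classes}

Let $L$ be an AEC with a unary predicate $J$. Consider the following properties:

\begin{itemize}
\item $(B_\lambda)$: $L_\lambda\neq\emptyset$, and for $M,M'\in L_\lambda$, every bijection $J(M)\to J(M')$ extends to an isomorphism $M\cong M'$.
\item $(R_\lambda)$: Let $M\prec N$ and $M'\prec N'$ be in $L_\lambda$, with $|J(N)\setminus M|=\lambda$. For any $f:M\cong M'$ and any bijection $g:J(N)\setminus M\to J(N')\setminus M'$, the map $f\cup g$ extends to an isomorphism $N\cong N'$.
\end{itemize}

\begin{mydef}
$L$ is \emph{based} if every proper extension enlarges $J$, and $(B_\theta)$ holds for almost all $\theta$.
\end{mydef}

By the first condition, $|J(M)|=\|M\|$ whenever $\|M\|>\LS(L)$. So a based class is categorical in almost all $\theta$, and Section \ref{types} applies to it.

\begin{lem}\label{based-geometric}
A based class has $(R_\theta)$ for almost all $\theta$.
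\end{lem}
\begin{proof}
Let $\theta$ be a level at which $(B_\theta)$ holds, and let $M\in L_\theta$. Let $\bar a,\bar a'$ be $n$-tuples of distinct elements of $J$, in extensions of $M$ and disjoint from $M$. We claim that $\bar a\equiv^\theta_M\bar a'$.

Suppose they have different types over a small $D\subseteq M$. Let $\kappa=|D|+\LS(L)$ and $\nu=2^\kappa$. Realize their types in $M$ repeatedly, each time over $D$ and the earlier choices. This gives pairwise disjoint tuples $\bar u_i\equiv_D\bar a$ and $\bar v_i\equiv_D\bar a'$ in $M$, for $i<\nu$.

For $X\subseteq\nu$, $(B_\theta)$ gives an automorphism $\sigma_X$ of $M$ that swaps $\bar u_i$ with $\bar v_i$ for $i\in X$, and fixes the other $\bar u_i$. The $2^\nu$ tuples $\sigma_X(D)$ have distinct types over $\{\bar u_i:i<\nu\}$. This contradicts Proposition \ref{basic}(\ref{count}).

By the case $n=1$, $L$ is geometric, with $J$ as its set of points. By the general case, every such tuple has the type of an independent one. So $J(N)\setminus M$ is a basis of $N$ over $M$, and Theorem \ref{relative} applies.
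\end{proof}

\subsection{Spans}

\begin{mydef}
Let $L$ be based. A \emph{span} is a structure with three sorts, carrying models $M,N_1,N_2\in L$, together with the following for $\ell=1,2$:
\begin{enumerate}
\item An embedding $\iota_\ell:M\to N_\ell$.
\item A bijection $e_\ell:J(M)\to J(N_\ell)\setminus\iota_\ell[M]$.
\end{enumerate}
We write it as $(M,N_1,N_2;e_1,e_2)$. The $\iota_\ell$ are inclusions unless we say otherwise. Its distinguished predicate is $J(M)$. Let $\Sp(L)$ be the class of spans, where $X\prec Y$ means that $X$ is a substructure of $Y$ which is strong in each sort.
\end{mydef}

We do not require that a span can be amalgamated. The maps $e_\ell$ force the three dimensions of a span to agree, which is what allows $\Sp(L)$ to be categorical.

\begin{lem}\label{span-lemma}
Let $L$ be based.
\begin{enumerate}
\item\label{span-based} $\Sp(L)$ is a based AEC, and $\LS(\Sp(L))\le\LS(L)$.
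\item\label{span-R} If $\lambda>\LS(L)$ and $\Sp(L)$ has $(B_\lambda)$, then $L$ has $(R_\lambda)$.
\end{enumerate}
\end{lem}
\begin{proof} \
\begin{enumerate}
\item Coherence and the chain axioms hold sort by sort. In the union of a chain, each $\iota_\ell$ is an embedding and each $e_\ell$ is a bijection onto the required set. For the L\"owenheim--Skolem axiom, alternate $\omega$ times between taking submodels in each sort and closing under $\iota_\ell$, $e_\ell$ and their inverses.

If an extension of spans does not enlarge $J(M)$, then it does not enlarge $J(N_\ell)$ either, so it is not proper.

By Lemma \ref{based-geometric}, it remains to show that $\Sp(L)$ has $(B_\theta)$ whenever $\theta>\LS(L)$ and $L$ has $(B_\theta)$ and $(R_\theta)$. A span of size $\theta$ can be made from submodels of any larger member of $L$. Given two such spans and a bijection $\pi:J(M)\to J(M')$, extend $\pi$ to $f:M\cong M'$. Then apply $(R_\theta)$ to $\iota'_\ell f\iota_\ell^{-1}$ and $e'_\ell\pi e_\ell^{-1}$, for $\ell=1,2$.

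\item Let $M,N,M',N',f,g$ be as in $(R_\lambda)$. Fix a bijection $e:J(M)\to J(N)\setminus M$, and consider the spans
\[
(M,N,N;e,e)\qquad\text{and}\qquad(M,N,N';e,ge),
\]
where $\iota_2=f$ in the second. The identity on $J(M)$ extends to an isomorphism $(h,h_1,h_2)$ between them. Then $h_1\restriction M=h$, $h_2\restriction M=fh$, $h_1e=e$ and $h_2e=ge$. So $h_2h_1^{-1}$ extends $f\cup g$. \qedhere
\end{enumerate}
\end{proof}

The induction below trades a cardinal for a dimension, as in Shelah's theory of excellence \cite{sh87,sv}. Iterated spans take the place of independent systems.

\begin{thm}\label{engine}
Let $L$ be based. There is a cardinal $\mu$ such that:
\begin{enumerate}
\item $L$ has $(B_\lambda)$ for every $\lambda\ge\mu$.
\item\label{engine-R} Let $M\prec N$ and $M'\prec N'$ be in $L_{\ge\mu}$, with $|J(N)\setminus M|=\|N\|$. For any $f:M\cong M'$ and any bijection $g:J(N)\setminus M\to J(N')\setminus M'$, the map $f\cup g$ extends to an isomorphism $N\cong N'$.
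\end{enumerate}
\end{thm}
\begin{proof}
Let $L^0=L$ and $L^{n+1}=\Sp(L^n)$. These classes are based, so there is $\mu>\LS(L)$ at which they all have $(B_\mu)$\footnote{An AEC is coded by its small models and their embeddings. The closed unbounded classes produced by our proofs are defined uniformly from such codes, so countably many of them can be intersected in ZFC.}. We prove $(B_\lambda)$ and the case $\|N\|=\lambda$ of (\ref{engine-R}), for all the $L^n$ at once, by induction on $\lambda\ge\mu$. For $\lambda=\mu$, use Lemma \ref{span-lemma}(\ref{span-R}). Let $\lambda>\mu$.

First consider (\ref{engine-R}) when $\|M\|<\lambda=\|N\|$. Write $N$ and $N'$ as unions of continuous chains $(M_\alpha)_{\alpha<\lambda}$ and $(M'_\alpha)_{\alpha<\lambda}$, starting at $M$ and $M'$, such that:
\begin{itemize}
\item $\|M_\alpha\|=\|M\|+|\alpha|=|J(M_{\alpha+1})\setminus M_\alpha|$.
\item $g$ maps $J(M_\alpha)\setminus M$ onto $J(M'_\alpha)\setminus M'$.
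\end{itemize}
Extend $f$ along the chains, in agreement with $g$. Use the induction hypothesis at successors and take unions at limits.

Next, let $\pi:J(N)\to J(N')$ be a bijection, with $N,N'\in L^n_\lambda$. Choose $M\prec N$ and $M'\prec N'$ of size $\mu$ with $\pi[J(M)]=J(M')$. Apply $(B_\mu)$ to them, and then the previous paragraph. Since $L^n$ has arbitrarily large models, $L^n_\lambda\neq\emptyset$. Thus every $L^n$ has $(B_\lambda)$.

The remaining case of (\ref{engine-R}) for $L^n$ is $(R_\lambda)$. It follows from $(B_\lambda)$ for $L^{n+1}$, by Lemma \ref{span-lemma}(\ref{span-R}).
\end{proof}

\section{Applications}\label{applications}

\begin{hypothesis}\label{tail}
Until Section \ref{one-sec}, $K$ is an AEC categorical in all sufficiently large cardinals.
\end{hypothesis}

\subsection{Amalgamation}

Fix a limit level $\theta$ of $K$ such that $K$ is categorical in $\theta^+$. Apply Lemma \ref{density} to a single element. We get models $M\prec N$ in $K_\theta$, an element $a\in N\setminus M$, and a small $C\subseteq M$ that isolates $a$.

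Let $K^*$ consist of the members of $K_{\ge\theta}$, expanded by constants for a tuple $C'\equiv C$ and by the predicate $P=\{a':a'C'\equiv aC\}$. This is an AEC, and every member of $K_{\ge\theta}$ has an expansion in it.

\begin{lem}\label{kstar}
$K^*$ is geometric.
\end{lem}
\begin{proof}
By Lemma \ref{level}(\ref{homog}), $K^*$ is categorical in all levels of $K$ from $\theta$ on, and at a common level its types are the types of $K$ over the constants. So $(G_2)$ holds because $C$ isolates $a$.

Suppose $(G_1)$ fails. By the L\"owenheim--Skolem axiom, it fails for two models of size $\theta$. By categoricity, every member of $K^*_\theta$ has a proper extension with no new point. A chain of such extensions gives $N_1\in K^*_{\theta^+}$ with at most $\theta$ points. In the same way, the pair $M\prec N$ above gives $N_2\in K^*_{\theta^+}$ with $\theta^+$ points.

Since $\theta^+$ is a categoricity cardinal, the constants of $N_1$ and $N_2$ are $\sim_{\theta^+}$-equivalent. So $N_2$ embeds into $N_1$ over the constants, which is absurd.
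\end{proof}

From now on, $\theta_*$, $M_*$ and bases refer to $K^*$. Let $L$ consist of the models $N\in K^*$ of size at least $\lambda_{\theta_*}$, expanded by constants for a submodel $M_0\equiv M_*$ and by a predicate $J$ for a basis of $N$ over $M_0$. A substructure is strong if it is strong in $K^*$.

This is an AEC, by the finite character of $\cl_{M_0}$. It is based, by $(G_1)$ and Theorem \ref{absolute}. Fix $\mu>\LS(L)$ satisfying Theorem \ref{engine} for both $L$ and $\Sp(L)$. Every member of $K^*_{\ge\mu}$ has an expansion in $L$, so $K^*$ is categorical in all $\lambda\ge\mu$.

\begin{lem}\label{full}
Let $M\prec N$ and $M'\prec N'$ be in $K^*_{\ge\mu}$, with bases $S$ of $N$ over $M$ and $S'$ of $N'$ over $M'$. Assume $|S|=\|N\|$. Then any $f:M\cong M'$ and any bijection $S\to S'$ have a common extension to an isomorphism $N\cong N'$.
\end{lem}
\begin{proof}
Expand $M$ to a member of $L$, with predicate $J$, and copy this expansion to $M'$ by $f$. Expand $N$ by $J\cup S$ and $N'$ by $f[J]\cup S'$. Now apply Theorem \ref{engine}.
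\end{proof}

\begin{thm}[Amalgamation]\label{ap}
$K_{\ge\mu}$ and $K^*_{\ge\mu}$ have amalgamation, joint embedding, and no maximal models.
\end{thm}
\begin{proof}
By categoricity, every model in either class is isomorphic to some $E(\lambda)$. So joint embedding holds, and every model has extensions of all larger sizes.

Let $M\prec N_1,N_2$. Choosing constants in $M$ if necessary, we work in $K^*$. We may assume $\|N_1\|=\|N_2\|>\|M\|$. By $(G_1)$ and the L\"owenheim--Skolem axiom, the bases of $N_1$ and $N_2$ over $M$ have size $\|N_1\|$. By Lemma \ref{full}, $N_1\cong N_2$ over $M$.
\end{proof}

\subsection{Forking}

We now work in the monster model $\C$ of $K^*_{\ge\mu}$. All models have size at least $\mu$, and ``conjugate'' refers to automorphisms of $\C$.

\begin{lem}\label{one-face}
Let $S$ and $S'$ be independent over $M$ and $M'$ respectively. Any $f:M\cong M'$ and any bijection $S\to S'$ have a common extension to an automorphism of $\C$.
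\end{lem}
\begin{proof}
Complete $S$ and $S'$ to bases of one much larger model, and use Lemma \ref{full}.
\end{proof}

\begin{mydef}[Nonforking]
For $M\prec N_1,N_2$, write $N_1\nf_MN_2$ if $P(N_1)$ and $P(N_2)$ are independent from each other in the pregeometry $\cl_M$. Equivalently, some (or every) basis of $N_1$ over $M$ is independent over $N_2$. For a set $A$, write $A\nf_MN$ if $A\subseteq N_1$ for some $N_1\nf_MN$.
\end{mydef}

On models, this relation is symmetric and monotone. By Lemma \ref{one-face}, any $N_1\succ M$ has a conjugate over $M$ which is independent from a given $N_2\succ M$. Directly from the definition, for $N_2\prec N_3$:
\begin{equation}\label{trans}
N_1\nf_MN_2,\quad N_1\prec Q,\quad Q\nf_{N_2}N_3\quad\Longrightarrow\quad N_1\nf_MN_3.\tag{$\dagger$}
\end{equation}

The main point is uniqueness. For this we apply Theorem \ref{engine} to $\Sp(L)$.

\begin{lem}\label{two-faces}
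Let $N_1\nf_MN_2$, with $\|N_1\|=\|M\|$, and let $T$ be $\cl_M$-independent over $P(N_1)\cup P(N_2)$. Assume the same of $M',N'_1,N'_2,T'$. Let $f_\ell:N_\ell\cong N'_\ell$, for $\ell=1,2$, extend one isomorphism $M\cong M'$, and let $g:T\to T'$ be a bijection. Then $f_1\cup f_2\cup g$ extends to an automorphism of $\C$.
\end{lem}
\begin{proof}
We may assume that $f_2$ is the identity. Let $S_\ell$ be a basis of $N_\ell$ over $M$, and let $\lambda$ exceed the sizes of all the data.

We make three enlargements, using Lemma \ref{one-face}. Each time, the new basis points are taken independent over a model containing everything so far. First, enlarge $N_1$, $N'_1$ and $f_1$ so that $|S_1|=\|M\|$. Second, enlarge $N_2$ so that $|S_2|=\lambda$. Third, enlarge $T$, $T'$ and $g$ so that $|T|=\lambda$, and $S_1\cup T$ and $f_1[S_1]\cup T'$ are bases over $N_2$ of models $N$ and $N'$ containing $N_1$ and $N'_1$ respectively.

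Expand $M$ to a member of $L$, with predicate $J$. Expand the other models by adding to $J$ the bases just chosen. Fix a bijection $e:J\cup S_2\to S_1\cup T$ with $e[J]=S_1$, and let $e'=(f_1\cup g)e$. In $\Sp(L)$,
\begin{align*}
(M,N_1,N_1;e\restriction J,e\restriction J)&\prec(N_2,N,N;e,e),\\
(M,N_1,N'_1;e\restriction J,e'\restriction J)&\prec(N_2,N,N';e,e').
\end{align*}
The spans on the left are isomorphic by $(\mathrm{id},\mathrm{id},f_1)$. By Theorem \ref{engine}(\ref{engine-R}), this map and the identity on $S_2$ extend to an isomorphism $(h,h_1,h_2)$ of the spans on the right.

Both $h_1$ and $h_2$ extend $h$. Also, $h_1$ fixes $N_1\cup T$, while $h_2$ extends $f_1\cup g$. So $h_2h_1^{-1}:N\cong N'$ fixes $N_2$ and extends $f_1\cup g$.
\end{proof}

\begin{lem}\label{model-uniq}
Let $N_1\nf_MN_2$ and $N'_1\nf_MN_2$. Every $f:N_1\cong N'_1$ fixing $M$ extends to an automorphism of $\C$ fixing $N_2$.
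\end{lem}
\begin{proof}
Let $(M_\alpha)_{\alpha\le\gamma}$ be a continuous chain from $M$ to $N_1$, with $\|M_{\alpha+1}\|=\|M_\alpha\|$. Build continuous chains of models $Q_\alpha\succ M_\alpha$ and embeddings $h_\alpha:Q_\alpha\to\C$ such that:
\begin{enumerate}
\item $Q_0=N_2$, $h_0$ is the identity, and $h_\alpha$ extends $f\restriction M_\alpha$.
\item $N_1\nf_{M_\alpha}Q_\alpha$ and $N'_1\nf_{f[M_\alpha]}h_\alpha[Q_\alpha]$.
\end{enumerate}

\emph{This is enough.} Any automorphism extending $h_\gamma$ is as desired.

\emph{This is possible.} At limits, (2) is preserved by Lemma \ref{localize} and finite character. At $\alpha+1$, take a model $Q$ containing $M_{\alpha+1}\cup Q_\alpha$. Let $T$ be a $\cl_{M_\alpha}$-basis of $P(Q)$ over $P(M_{\alpha+1})\cup P(Q_\alpha)$.

By Lemma \ref{two-faces}, we can move $Q$ over $M_{\alpha+1}\cup Q_\alpha$ so that $T$ becomes independent over a model containing $N_1\cup Q_\alpha$. Call the result $Q_{\alpha+1}$. By the same lemma, $h_\alpha\cup(f\restriction M_{\alpha+1})$ extends to an embedding $h_{\alpha+1}$ of $Q_{\alpha+1}$ that sends $T$ to a set independent over a model containing $N'_1\cup h_\alpha[Q_\alpha]$.

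Now $T$ and a basis of $Q_\alpha$ over $M_\alpha$ form a basis of $Q_{\alpha+1}$ over $M_{\alpha+1}$. This basis is independent over $N_1$, and its image is independent over $N'_1$. So (2) holds.
\end{proof}

\begin{thm}[Existence of forking]\label{forking}
$K_{\ge\mu}$ has exactly one independence relation with $(E)$, $(U)$ and $(L)$. It is symmetric and right transitive. Moreover, for all $A$ and $N$ there is $M\prec N$ of size at most $|A|+\mu$ with $A\nf_MN$.
\end{thm}
\begin{proof}
We first check the properties in $K^*_{\ge\mu}$. Invariance, monotonicity and $A\nf_MM$ are clear.

\emph{Extension.} Let $A\subseteq N_1\nf_MN$ and $N\prec N'$. Move a model containing $N_1\cup N$, over $N$, so that it is independent from $N'$. Then use (\ref{trans}).

\emph{Base monotonicity.} Let $A\subseteq N_1\nf_MN$ and $M\prec M'\prec N$. Take $Q\supseteq N_1\cup M'$, and an automorphism $\sigma$ fixing $M'$ with $\sigma[Q]\nf_{M'}N$. By (\ref{trans}), $\sigma[N_1]\nf_MN$. By Lemma \ref{model-uniq}, we may compose $\sigma$ with an automorphism fixing $N$ so that it fixes $N_1$. Then $\sigma[Q]$ witnesses $A\nf_{M'}N$.

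\emph{Uniqueness.} Note first that if $N_1\nf_MN$, then any $N^+\succ N_1$ has a conjugate over $N_1$ which is independent from $N$ over $M$. Indeed, make it independent over $N_1$ from a model containing $N_1\cup N$, and use symmetry and (\ref{trans}).

Now let $A\subseteq N_1\nf_MN$ and $f(A)\subseteq N'_1\nf_MN$, where $f$ is an automorphism fixing $M$. Take $N^+$ containing $N_1\cup f^{-1}[N'_1]$. Move $N^+$ over $N_1$, and $f[N^+]$ over $N'_1$, so that both become independent from $N$ over $M$. The two resulting models are isomorphic over $M$ by a map extending $f\restriction A$. Apply Lemma \ref{model-uniq}.

\emph{Local character.} The ``moreover'' part is Remark \ref{trace}, applied to $N$ and a model containing $A\cup N$. With base monotonicity, it gives $(L)$.

It remains to remove the constants. For $M\in K_{\ge\mu}$, each copy of $C$ in $M$ gives an independence relation with $(E)$, $(U)$ and $(L)$ on the AEC of extensions of $M$, with the elements of $M$ named. By Fact \ref{canon}, these relations coincide. So $\nf_M$ does not depend on the copy, and we obtain the desired relation on $K_{\ge\mu}$. The other assertions are Fact \ref{canon}.
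\end{proof}

\begin{cor}[Tameness]\label{tame}
$K_{\ge\mu}$ is $\mu$-tame. More generally, it is $(\mu+\alpha)$-tame for types of length $\alpha$, for every cardinal $\alpha$.
\end{cor}
\begin{proof}
Given two such types over $N$, choose $M\prec N$ of size at most $\mu+\alpha$ over which neither forks. If they agree over $M$, they are equal by $(U)$.
\end{proof}

\subsection{Coheir and dimension}

Question 7.2 of \cite{bgkv} asks when nonforking agrees with the coheir relation of \cite{bg}. Here it does, both for small sets and for models.

\begin{cor}
Let $M\prec N$ be in $K_{>\mu}$. Let $A$ be a set of size at most $\mu$, or a model extending $M$. Then $A\nf_MN$ if and only if, for all $A^-\subseteq A$ of size at most $\mu$ and all $N^-\prec N$ of size $\mu$, $\gtp(A^-/N^-)$ is realized in $M$.
\end{cor}
\begin{proof}
Independence of models is tested on finite tuples of points, so we may assume $|A|\le\mu$ and $A^-=A$. Given $N^-$, use local character and Remark \ref{trace} to find $M_1\prec M$ and $N_1\prec N$ of size $\mu$ with
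\[
N^-\prec N_1,\qquad N_1\nf_{M_1}M,\qquad A\nf_{M_1}M,\qquad A\nf_{N_1}N .
\]
Every $B\subseteq M$ satisfies $B\nf_{M_1}N_1$.

If $A\nf_MN$, then $A\nf_{M_1}N_1$ by transitivity. By Lemma \ref{full}, $M$ realizes $\gtp(A/M_1)$, and by $(U)$ any such realization realizes $\gtp(A/N_1)$. Conversely, if $M$ realizes $\gtp(A/N_1)$, then $A\nf_{M_1}N_1$. By transitivity $A\nf_{M_1}N$, and so $A\nf_MN$.
\end{proof}

We can also remove the restriction on $|S|$ from Lemma \ref{full}. The argument is modeled on the construction of primes in \cite[Chapter III]{shbook}.

\begin{thm}[Dimension]\label{dimension}
Let $M\in K^*_{>\mu}$. For every cardinal $d$, finite or infinite, $M$ has an extension with a basis of size $d$ over $M$. Every bijection between bases of two extensions of $M$ extends to an isomorphism over $M$.
\end{thm}
\begin{proof}
Extensions of dimension one exist at limit levels. By Remark \ref{trace} and categoricity, they exist over every model of size at least $\mu$. Iterating gives every $d$.

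Let $g:S\to S'$ be a bijection between bases of $N$ and $N'$ over $M$. By Lemma \ref{full}, we may assume that all three models have size $\lambda$. By Remark \ref{trace}, write $M$ and $N$ as unions of continuous chains $(M_\alpha)_{\alpha<\lambda}$ and $(N_\alpha)_{\alpha<\lambda}$, where $M_\alpha\prec N_\alpha$ have size $\mu+|\alpha|$ and $S\cap N_\alpha$ is a basis of $N_\alpha$ over $M_\alpha$.

We build a continuous chain of embeddings $f_\alpha:N_\alpha\to N'$ that fix $M_\alpha$ and agree with $g$. Lemma \ref{one-face} (at $0$) and Lemma \ref{two-faces} (at successors) give such an embedding into $\C$. Its prescribed values lie in a submodel of $N'$ of size less than $\lambda$. By Lemma \ref{full}, its image can be moved into $N'$ over that submodel.

The image of $\bigcup_\alpha f_\alpha$ contains $M\cup S'$, so it is $N'$ by $(G_1)$.
\end{proof}

\subsection{Categoricity in one cardinal}\label{one-sec}

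We now drop Hypothesis \ref{tail}. The following is the main theorem of the preprint \cite{oai}.

\begin{fact}\label{ecc}
For every infinite cardinal $\kappa$ there is a cardinal $\mu_0(\kappa)$ such that, if an AEC $K$ with $\LS(K)\le\kappa$ is categorical in some $\lambda\ge\mu_0(\kappa)$, then it is categorical in every $\lambda\ge\mu_0(\kappa)$.
\end{fact}

\begin{cor}\label{one-cardinal}
For every infinite cardinal $\kappa$ there is a cardinal $\mu$ with the following property. Let $K$ be an AEC with $\LS(K)\le\kappa$, categorical in some $\lambda\ge\mu$. Then $K_{\ge\mu}$ has a monster model, is $\mu$-tame, and has exactly one independence relation with $(E)$, $(U)$ and $(L)$.
\end{cor}
\begin{proof}
Up to renaming the vocabulary, there is only a set of AECs with L\"owenheim--Skolem number at most $\kappa$. Take $\mu$ above $\mu_0(\kappa)$, and above the cardinal found in this section for each of them that satisfies Hypothesis \ref{tail}. That cardinal can be replaced by any larger one, so Fact \ref{ecc}, Theorems \ref{ap} and \ref{forking}, and Corollary \ref{tame} apply.
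\end{proof}

\section{Conclusion}

The monster model and tameness are not extra assumptions on the large models of an eventually categorical AEC, and the canonical forking relation of \cite{bgkv} always exists there. Our threshold, however, comes from the axiom of replacement. The original conjecture of Grossberg and VanDieren asks for a tameness cardinal below the Hanf number, and we have not proved that form.

\begin{question}
Let $K$ be categorical on a tail. Do amalgamation and tameness hold from $\beth_{(2^{\LS(K)})^+}$ on?
\end{question}

The bound in Corollary \ref{tame} also depends on the length of the types. Our methods say little about long tuples that do not enumerate models.

\begin{question}
Are the large models of such a class fully tame and fully type short?
\end{question}

\end{document}
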